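# The Jacobi–Perron, Brun and Selmer algorithms are not strongly convergent in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the second Lyapunov exponents of the Jacobi–Perron, Brun and Selmer continued fraction algorithms are positive in all sufficiently large dimensions, with explicit thresholds. In these dimensions, strong convergence fails at almost every point. This disproves the conjecture, going back to Lagarias, that classical algorithms converge strongly in every dimension, and confirms for these three algorithms a prediction of Berthé, Steiner and Thuswaldner. The approximation exponent of Selmer's algorithm even tends to zero. The proofs use no computer assistance.

## 1. Introduction

Let $d\ge2$. The three algorithms act on row vectors $y=(y_0,\dots,y_d)\ge0$ whose largest coordinate is $y_0$. We ignore null sets throughout.

- **Jacobi–Perron.** Put $b_j=\lfloor y_j/y_d\rfloor$ and replace $y$ by $(y_d,\ y_0-b_0y_d,\dots,y_{d-1}-b_{d-1}y_d)$. This is the usual map with $y_1,\dots,y_d$ listed in reverse order.
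- **Brun.** Let $y_J=\max_{i\ge1}y_i$ and $a=\lfloor y_0/y_J\rfloor$. Replace $(y_0,y_J)$ by $(y_J,\ y_0-ay_J)$. Up to the order of coordinates, this is also the modified Jacobi–Perron algorithm and the $d$-dimensional Gauss map.
- **Selmer.** For $y_0\ge\dots\ge y_d$, replace $y_0$ by $y_0-y_d$ and sort. We work on the invariant cone $y_{d-1}+y_d\ge y_0$, which almost every orbit enters [15, Theorem 22].

Start from $y=(1,x)$. After $n$ steps, $y=y^{(n)}A^{(n)}$ for a nonnegative unimodular matrix $A^{(n)}$. Its rows give rational approximations $A^{(n)}_{ij}/A^{(n)}_{i0}$ to $x_j$. The algorithm *converges strongly* at $x$ if
$$\operatorname{err}_n(x)=\max_{i,j}\big|A^{(n)}_{ij}-A^{(n)}_{i0}x_j\big|\longrightarrow0 .$$

We use the following standard facts; see [12, Theorem 4.1], [10] and [5, §§2–3]. Each algorithm has an ergodic invariant probability measure equivalent to Lebesgue measure. The cocycle $A^{(n)}$ has Lyapunov exponents $\lambda_1>\lambda_2\ge\cdots$, with $\lambda_1>0$, and
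$$\lim_{n\to\infty}\tfrac1n\log\operatorname{err}_n(x)=\lambda_2\quad\text{for almost every }x. \tag{1}$$
The almost sure uniform approximation exponent is $\eta=1-\lambda_2/\lambda_1$. Dirichlet's exponent, for comparison, is $1+1/d$.

### Previous results

For $d=2$, it is known that $\lambda_2<0$ for Jacobi–Perron (see Broise-Alamichel and Guivarc'h [7]), for Brun (Fujita, Ito, Keane and Ohtsuki [8]; Meester [13]), and for Selmer (Nakaishi [14]). For $d=3$, there are computer-assisted proofs that $\lambda_2<0$ for Brun (Hardcastle and Khanin [9, 10]) and for Selmer (Berthé, Steiner and Thuswaldner [5]). The Jacobi–Perron spectrum is simple in every dimension [7].

It was conjectured that $\lambda_2<0$ in all dimensions; see [12, 9] and the account in [5, §§1, 3]. The simulations in [5] indicate instead that $\lambda_2>0$ for Selmer from $d=4$, and for the other two algorithms from about $d=10$. The later accounts [6, 11] still describe this as numerical evidence. To my knowledge, the sign of $\lambda_2$ had not been established for any of the three algorithms in any dimension $d\ge4$.

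### The new result

**Theorem.**

1. *For the Jacobi–Perron algorithm and every $d\ge10^6$,*
$$\lambda_2\ge\frac1{5\cdot10^6+25\log d}>0 .$$
2. *For Brun's algorithm, $\lambda_2>0$ for every $d\ge10^9$. As $d\to\infty$,*
$$\eta\le\frac12+O\Big(\frac{\log\log d}{\log d}\Big).$$
3. *For Selmer's algorithm and every $d\ge400$, we have $\lambda_2>0$ and*
$$\eta\le\frac{18(\log d+13)}d .$$

*In each case, $\operatorname{err}_n(x)$ tends to infinity exponentially fast for almost every $x$.*

Part 2 also holds for the additive Brun algorithm. Its exponents are those above divided by the mean of the digit $a$, which is finite for $d\ge2$.

### Method

The starting point is the dual approach of Assaf et al. [1] to the triangle map. They follow the recurrence for the vertices of the nested cylinders, in which each new vertex is a Farey sum of earlier ones. From it they derive *lower* bounds for the widths of the cylinders, and so find digit sequences whose cylinders do not shrink to a point.

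We use the corresponding dual recurrences for typical digit sequences. The cylinders now do shrink, but we show that they shrink more slowly than the reciprocals of the denominators. Probabilistic estimates replace the planar geometry of [1].

## 2. The random model

Choose a column vector $q\ge0$ with $q_0>0$, possibly at random. Given $q$, let $Y$ have density proportional to $e^{-y\cdot q}$ on the cone of the algorithm. Then $Q=Y\cdot q$ has the Gamma$(d+1)$ law. It is independent of $q$ and of the ray of $Y$, and hence of all the digits.

Let $p$ be a column vector, determined by $q$ and not proportional to it. Put
$$\xi=\frac{Y\cdot p}{Y\cdot q},\qquad q^{(n)}=A^{(n)}q,\qquad p^{(n)}=A^{(n)}p,\qquad e^{(n)}=p^{(n)}-\xi q^{(n)} .$$
Both $Q$ and $\xi$ are unchanged when $(Y,p,q)$ is replaced by $(Y^{(n)},p^{(n)},q^{(n)})$.

Let $\mathcal F_n$ be generated by $q$ and the first $n$ digits. The map $Y\mapsto Y^{(n)}$ is linear and preserves volume on each cylinder. Therefore:

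> Given $\mathcal F_n$, the vector $Y^{(n)}$ has density proportional to $e^{-y\cdot q^{(n)}}$ on the image $\mathcal K_n$ of the cylinder.

Since $Y\cdot e^{(0)}=0$, formula (1) gives $\limsup\frac1n\log\|e^{(n)}\|\le\lambda_2$ almost surely. In each application, $e^{(0)}$ will be bounded and the logarithms of the one-step matrix norms will be bounded in $L^2$, uniformly in time. Then $\frac1n\log^+\|e^{(n)}\|$ is uniformly integrable, and Fatou's lemma gives
$$\limsup_{n\to\infty}\tfrac1n\,\mathbb E\log\|e^{(n)}\|\le\lambda_2. \tag{2}$$

For Brun and Selmer we make the model stationary, using the natural extension method of Arnoux and Nogueira [2]. Suppose that $(y,q)\mapsto(y^{(1)},q^{(1)})$ is a bijection of a product of two cones. In the charts $y=(1,x)$, $q=(1,u)$, the induced map on pairs of rays has Jacobian $(y_0^{(1)}q_0^{(1)})^{-d-1}$. Since $y\cdot q$ is invariant, this map preserves
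$$(1+x\cdot u)^{-d-1}\,dx\,du. \tag{3}$$
If this measure is finite, normalize it and draw the ray of $q$ from its marginal. The rays of $(Y^{(n)},q^{(n)})$ then have the law (3) for every $n$.

## 3. An anti-concentration lemma

A *tree cone* is a cone
$$\mathcal K=\{y\ge0:\ y_i\le y_{P(i)}\text{ for }1\le i\le d\},\qquad 0\le P(i)<i .$$
We regard $P(i)$ as the parent of $i$ in a tree with root $0$. For $Y\in\mathcal K$, define the *slacks*
$$c_0=Y_0,\qquad c_i=Y_i-\max\big(\{0\}\cup\{Y_l:P(l)=i\}\big)\quad(i\ge1).$$

**Lemma 1.** *Fix $q\ge0$ with $q_0>0$, and $p$ not proportional to $q$. Let $Y$ have density proportional to $e^{-y\cdot q}$ on a tree cone. Put $e=p-\xi q$, $w=q_0Y_0/Q$ and*
$$D=\log\frac{\big(\sum_{i=0}^dc_i^2e_i^2\big)^{1/2}}{Y_0|e_0|}.$$
*Then $D\ge0$ and $\mathbb ED\le\mathbb E\log(1/w)+3.14$.*

*Proof.* The term $i=0$ shows that $D\ge0$. Put $f=p-(p_0/q_0)q$ and $S=Y\cdot f$. Then $f_0=0$, $S\ne0$ almost surely, and $e=f-(S/Q)q$. In particular $Y_0|e_0|=w|S|$.

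Let $F=(\sum c_i^2f_i^2)^{1/2}$. Since $\sum c_iq_i\le Q$, the triangle inequality gives $(\sum c_i^2e_i^2)^{1/2}\le F+|S|$. Hence
$$D\le\log(1/w)+\log(1+F/|S|).$$

Split $\{1,\dots,d\}$ into two classes according to the parity of the depth in the tree. Fix a class $\Gamma$ and condition on all coordinates outside it. No two elements of $\Gamma$ are adjacent. So the slacks $c_i$, $i\in\Gamma$, are now independent, and each has a nonincreasing density on an interval starting at $0$.

By Khinchine's representation of such laws, we may write $c_i=R_iU_i$, where all the factors are independent and the $U_i$ are uniform on $[0,1]$. Given the $R_i$,
$$S=\text{const}+\sum_{i\in\Gamma}f_iR_iU_i .$$
Ball's theorem [4] says that every hyperplane section of a unit cube has volume at most $\sqrt2$. So the conditional density of $S$ is at most $\sqrt2\,(\sum_\Gamma f_i^2R_i^2)^{-1/2}$. Since $c_i\le R_i$,
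$$\mathbb P\Big(|S|\le\varepsilon\big(\textstyle\sum_\Gamma c_i^2f_i^2\big)^{1/2}\Big)\le2\sqrt2\,\varepsilon .$$
This also holds, trivially, if $f$ vanishes on $\Gamma$.

One of the two classes carries at least half of $F^2$. Thus $\mathbb P(|S|\le\varepsilon F)\le8\varepsilon$, and
$$\mathbb E\log(1+F/|S|)\le\int_0^1\log(1+8/t)\,dt=9\log9-8\log8<3.14.\qquad\square$$

We apply the lemma at time $n$, conditionally on $\mathcal F_n$, and write $D_n$, $w_n$, $c_i^{(n)}$ for the corresponding quantities.

## 4. The Jacobi–Perron algorithm

Take $q=(1,0,\dots,0)$ and $p=(0,1,\dots,1)$. One step acts on column vectors by
$$v_0'=v_d+\sum_{j<d}b_jv_j,\qquad v'_{j+1}=v_j .$$
Write $t_n=Y_0^{(n)}$, $\hat q_n=q_0^{(n)}$ and $\hat e_n=e_0^{(n)}$. For $n<0$ set $\hat q_n=0$ and $\hat e_n=1$. Then
$$q_j^{(n)}=\hat q_{n-j},\qquad e_j^{(n)}=\hat e_{n-j},$$
and $\hat q_n$ is nondecreasing.

**Every $\mathcal K_n$ is a tree cone.** This holds for $n=0$ with $P\equiv0$. Suppose it holds at time $n$, and fix a digit $(b_j)$ that occurs with positive probability. The digit imposes $0\le y'_i\le y_0'$ for all $i$.

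The old constraint $y_d\le y_{P(d)}$ says only that $b_{P(d)}\ge1$. For $1\le j<d$, the old constraint $y_j\le y_{P(j)}$ is automatic if $b_j<b_{P(j)}$, and becomes $y'_{j+1}\le y'_{P(j)+1}$ if $b_j=b_{P(j)}$. So $\mathcal K_{n+1}$ is the tree cone with
$$P'(1)=0,\qquad P'(j+1)=\begin{cases}P(j)+1&\text{if }b_j=b_{P(j)},\\0&\text{otherwise.}\end{cases} \tag{4}$$

Every tree cone contains $\{y_0\ge\dots\ge y_d\ge0\}$. Given $\mathcal F_n$, the vector $(Y_j^{(n)}/t_n)_{j\ge1}$ has density proportional to $(1+\sum_j x_j\hat q_{n-j}/\hat q_n)^{-d-1}$ on its support. This density is therefore at most $d!\,(d+1)^{d+1}$. That verifies the integrability hypothesis for (2).

**Growth of the denominators.** The vertex $d$ is always a leaf. Given $\mathcal F_n$ and the other coordinates, $Y_d^{(n)}$ therefore has a nonincreasing density on $[0,t_n]$. So the next digit satisfies $\mathbb P(b_0\ge k\mid\mathcal F_n)\ge1/k$, and
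$$\mathbb E[1/b_0\mid\mathcal F_n]\le\sum_{k\ge1}\frac1{k^2(k+1)}=\frac{\pi^2}6-1<r:=\frac23 .$$
Since $t_{n+1}\le t_n/b_0$ and $\hat q_{n+1}\ge b_0\hat q_n$, we obtain
$$\mathbb E[t_n/t_m]\le r^{n-m},\qquad\mathbb E[\hat q_m/\hat q_n]\le r^{n-m}\qquad(0\le m\le n). \tag{5}$$
In particular $\mathbb E[1/w_n]\le\sum_{j\ge0}\mathbb E[\hat q_{n-j}/\hat q_n]\le3$. By Lemma 1 and Jensen's inequality,
$$\mathbb ED_n\le\log3+3.14. \tag{6}$$

**Lemma 2.** *For $1\le j\le\min(d,n)$ and $\varepsilon>0$,*
$$\mathbb P\big(c_j^{(n)}\le\varepsilon t_n\big)\le\varepsilon\big(3+(j+1)(d+1)r^j\big).$$

*Proof.* Put $m=n-j$. Condition on $\mathcal F_m$ and on $Y_1^{(m)},\dots,Y_d^{(m)}$, and let $M$ be the largest of these coordinates. Then $Z=Y_0^{(m)}$ has density
$$\varphi(z)=\hat q_me^{-\hat q_m(z-M)},\qquad z\ge M .$$
The divisors $t_{m+1},\dots,t_{m+j}$ are fixed by this conditioning, because the coordinate descending from $Z$ is first used as a divisor at step $m+d+1$.

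For $z\ge0$ put $R_0(z)=z$ and $R_i(z)=R_{i-1}(z)\bmod t_{m+i}$. Then $Y_j^{(n)}=R_j(Z)$. By (4), any child of $j$ at time $n$ descends from a child of the root at time $m$, and the two coordinates have had equal digits ever since. Their difference has not changed, so it is at least $Z-M$. Hence
$$c_j^{(n)}\ge\min\big(R_j(Z),\,Z-M\big).$$

By induction, $R_i(z)$ is the distance from $z$ to the nearest zero of $R_i$ on its left. Put $B_i=\{M\}\cup\{z>M:R_i(z)=0\}$. The minimum above is the distance from $Z$ to the nearest point of $B_j$ on its left. As $\varphi$ is decreasing, the conditional probability that $c_j^{(n)}\le\delta$ is at most $\delta\sum_{z\in B_j}\varphi(z)$.

Let $z\in B_i\setminus B_{i-1}$ and $t=t_{m+i}$. Then $R_{i-1}(z)$ is a positive multiple of $t$, so $z-t$ and $z$ are consecutive zeros of $R_i$. For fixed $i$, the intervals $(z-t,z)$ are therefore disjoint. At most one of them contains $M$, and for that one we use $\varphi(z)\le\hat q_m$. For the others, $\varphi(z)\le t^{-1}\int_{z-t}^z\varphi$. Since $B_0=\{M\}$,
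$$\sum_{z\in B_j}\varphi(z)\le(j+1)\hat q_m+\sum_{i=1}^j\frac1{t_{m+i}} .$$

Now take $\delta=\varepsilon t_n$ and average. By (5), $\sum_i\mathbb E[t_n/t_{m+i}]\le3$. Also $\hat q_nt_n\le Q$, and $Q$ is independent of the digits. Hence
$$\mathbb E[\hat q_mt_n]\le\mathbb EQ\cdot\mathbb E[\hat q_m/\hat q_n]\le(d+1)r^j.\qquad\square$$

**Proof of part 1.** Put $J=\lceil5\log(d+1)\rceil$ and $k=9\cdot10^5$. For $d\ge10^6$ we have $J+k\le d$ and $(d+1)^2r^J\le1$. For $J<j\le J+k$ and $n\ge d$, Lemma 2 gives $\mathbb P(c_j^{(n)}\le\varepsilon t_n)\le4\varepsilon$. Therefore
$$\mathbb E\log\big(t_n/c_j^{(n)}\big)\le1+\log4. \tag{7}$$

The numbers $\ell_n=\mathbb E\log|\hat e_n|$ are finite. This follows by induction from $|\hat e_n|\ge e^{-D_n}(Y_d^{(n)}/t_n)|\hat e_{n-d}|$ and the density bound above.

In the definition of $D_n$, keep only the terms with $J<j\le J+k$ and apply the arithmetic–geometric mean inequality:
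$$\log|\hat e_n|\ge\tfrac12\log k-D_n+\frac1k\sum_{j=J+1}^{J+k}\Big(\log\frac{c_j^{(n)}}{t_n}+\log|\hat e_{n-j}|\Big).$$
We have $\frac12\log k>6.85$ and $\log3+3.14+1+\log4<6.63$. So (6) and (7) give
$$\ell_n\ge\frac15+\frac1k\sum_{j=J+1}^{J+k}\ell_{n-j}\qquad(n\ge d).$$
By induction, $\ell_n\ge n/(5(J+k))-C_d$ for some constant $C_d$. By (2), $\lambda_2\ge1/(5(J+k))$, which implies the stated bound. $\square$

## 5. Brun's algorithm

Here every $\mathcal K_n$ equals $\mathcal K=\{y:0\le y_i\le y_0\}$. This is a tree cone with slacks $c_i=Y_i$. One step acts on column vectors by
$$(v_0,v_J)\mapsto(av_0+v_J,\ v_0).$$
The map $(y,q)\mapsto(y',q')$ is a bijection of $\mathcal K\times\mathcal K$: one recovers $J$ as the index of the largest of $q_1',\dots,q_d'$, and $a$ as $\lfloor q_0'/q_J'\rfloor$.

We use the stationary model (3) on $[0,1]^{2d}$, with $q=(1,u)$ and $p=(1,0,\dots,0)$. Its density is bounded, so (2) applies.

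At any given time, sort the non-root coordinates as $Y_{(1)}>\dots>Y_{(d)}$, and let $e_{(1)},\dots,e_{(d)}$ be the corresponding entries of $e$. Put
$$T_k=\log(Y_0/Y_{(k)}),\qquad L=2+\log(d+2).$$

**Lemma 3.** *At every time, $\mathbb ET_k\le Lk/(d-k+1)$ and $\mathbb E[1/w]\le L+2$.*

*Proof.* By stationarity it suffices to consider time $0$. Put $s=Y_0$ and $x_i=Y_i/Y_0$. The joint density of $(s,x,u)$ is proportional to $s^de^{-s(1+x\cdot u)}$. Define
$$G(v)=\int_0^v\frac{1-e^{-t}}t\,dt .$$
Then $s$ has density proportional to $e^{-s}G(s)^d$. Given $s$, the pairs $(x_i,u_i)$ are independent, and $\mathbb P(x_i\le t\mid s)=G(st)/G(s)$ for $0\le t\le1$.

Since $G(v)\le\min(v,\,1+\log^+v)$,
$$\frac{G(v)}{vG'(v)}=G(v)+\frac{G(v)}{e^v-1}\le2+\log^+v. \tag{8}$$
So, given $s$, the variable $-\log x_i$ has hazard rate at least $1/(2+\log^+s)$. It is therefore stochastically dominated by an exponential variable of mean $2+\log^+s$. As $s\le Q$, we have $\mathbb E(2+\log^+s)\le L$. The formula for exponential order statistics now gives
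$$\mathbb ET_k\le L\sum_{i=0}^{k-1}\frac1{d-i}\le\frac{Lk}{d-k+1}.$$

Integrating $(e^{-s}G(s)^d)'$ over $(0,\infty)$ gives $\mathbb E[G'(s)/G(s)]=1/d$. For $s\le d$, inequality (8) gives $1/s\le LG'(s)/G(s)$. Hence $\mathbb E[1/s]\le(L+1)/d$.

Given $s$ and $x_i$, the variable $u_i$ is exponential of rate $sx_i$, conditioned to be at most $1$. So $\mathbb E[x_iu_i\mid s]\le1/s$. Since $1/w=1+x\cdot u$, we get $\mathbb E[1/w]\le L+2$. $\square$

**Proof of part 2.** Let $d\ge10^9$ and $K=\lfloor d/L^2\rfloor$. Define
$$\Phi_k=\sum_{i=k}^d\log|e_{(i)}|,\qquad\Phi=\sum_{k=1}^K\Phi_k .$$
These quantities are integrable at every time. Indeed, initially $e_0=1-w$ and $e_i=-wu_i$. At later times, each non-root entry is an entry from the previous time, and $|e_0|\ge e^{-D-T_1}|e_{(1)}|$.

One step removes the pair $(Y_{(1)},e_{(1)})$ from the sorted list and inserts $(R,e_0)$, where $R=Y_0-aY_{(1)}$. Note that $R<Y_{(1)}$ and $R<Y_0/2$. If $Y_{(k)}>R$, then $\Phi_k$ changes by $\log|e_0/e_{(k)}|$. If $Y_{(k)}<R$, it does not change. Hence
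$$\Phi'-\Phi=\sum_{k=1}^{\kappa}\log|e_0/e_{(k)}|,\qquad\kappa=\#\{k\le K:Y_{(k)}>R\}\ge1 .$$

By the definition of $D$ and the arithmetic–geometric mean inequality,
$$e^{2D}e_0^2\ge e^{-2T_K}\sum_{k\le\kappa}e_{(k)}^2\ge\kappa\,e^{-2T_K}\prod_{k\le\kappa}|e_{(k)}|^{2/\kappa}.$$
So $\Phi'-\Phi\ge\kappa(\frac12\log\kappa-T_K-D)$. If $T_K<\log2$, then $\kappa=K$. Since $D,T_K\ge0$, it follows that
$$\frac{\Phi'-\Phi}K\ge\tfrac12(\log K)\,\mathbf 1_{\{T_K<\log2\}}-T_K-D .$$

Lemma 3 gives $\mathbb ET_K\le\tau:=L/(L^2-1)$. Lemmas 1 and 3 give $\mathbb ED\le\log(L+2)+3.14$. By Markov's inequality, $\mathbb E(\Phi'-\Phi)\ge K\gamma$ at every step, where
$$\gamma=\frac12\Big(1-\frac\tau{\log2}\Big)\log K-\tau-\log(L+2)-3.14 .$$
For $d\ge10^9$ we have $\tau<0.045$, and so
$$\gamma\ge0.46\log(d/L^2-1)-\log(L+2)-3.19 .$$
The right side exceeds $0.25$ at $d=10^9$ and increases from there on. Thus $\gamma>0$.

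Now $\Phi\le W\log\|e\|_\infty$, where $W=\sum_{k\le K}(d-k+1)\le Kd$. Therefore (2) gives
$$\lambda_2\ge K\gamma/W\ge\gamma/d>0 .$$

Finally, $q$ is strictly positive, so $\lambda_1$ is the growth rate of $q_0^{(n)}=\|A^{(n)}q\|_\infty$. We have $q_0^{(n)}\le Q/Y_0^{(n)}$, and each step multiplies $Y_0$ by $e^{-T_1}$. Hence $\lambda_1\le\mathbb ET_1\le L/d$, and $\eta\le1-\gamma/L$. Since $\gamma=\frac12\log d-2\log\log d+O(1)$, part 2 follows. $\square$

## 6. Selmer's algorithm

Here the cylinders are simplices. We show that two of their vertices stay almost independent for about $d^2/12$ steps. The following lemma says that two such vertices cannot both be very close to a continuously distributed point. We write $H$ for entropy and $I$ for mutual information, using natural logarithms.

**Lemma 4.** *Let $\xi$ be a bounded random variable with density at most $1/\sigma$. Let $Z_1,Z_2$ and $\Delta>0$ be random variables taking finitely many values, with $|Z_i-\xi|\le\Delta$. Then*
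$$\mathbb E\log(\sigma/\Delta)\le2I(Z_1;Z_2)+12 .$$

*Proof.* Put $M=\max(0,\lfloor\log(\sigma/\Delta)\rfloor)$ and $\mu=\mathbb EM$. Let $X=(M,\lfloor\xi e^M/\sigma\rfloor)$ if $M\ge1$, and $X=(0,0)$ otherwise. Each value of $X$ with first coordinate $m$ has probability at most $e^{-m}$. So $H(X)\ge\mu$.

Given $Z_i$ and $M$, there are at most three possible values of $X$. So $H(X\mid Z_i)\le H(M)+\log3$. The geometric law maximizes entropy for a given mean, so
$$H(M)\le1+\log(1+\mu)\le\log4+\tfrac14(1+\mu).$$
Since $I(X;Z_1)\le I(Z_2;Z_1)+H(X\mid Z_2)$, we get
$$\mu\le H(X)\le I(Z_1;Z_2)+H(X\mid Z_1)+H(X\mid Z_2)\le I(Z_1;Z_2)+2\log12+\tfrac12(1+\mu).$$
Thus $1+\mu\le2I(Z_1;Z_2)+4\log12+2$. The lemma follows because $\log(\sigma/\Delta)\le M+1$ and $4\log12+2<12$. $\square$

Assume from now on that $d\ge400$.

### 6.1. The Farey recurrence for the vertices

Use the coordinates
$$c=y_{d-1}-y_d,\qquad g_1=y_{d-1}+y_d-y_0,\qquad g_j=y_{j-2}-y_{j-1}\quad(2\le j\le d).$$
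They identify Selmer's cone with the positive orthant, and one step becomes
$$(c;g_1,\dots,g_d)\mapsto\big(|c-g_1|;\ g_2,\dots,g_d,\ \min(c,g_1)\big).$$
Define the digit of step $n$ by $\epsilon_n=1$ if $g_1>c$, and $\epsilon_n=0$ otherwise. Both branches map onto the whole orthant.

Let $V_0,\dots,V_d$ be the rows of $A^{(n)}$. Then $\sum y_iV_i=cC+\sum g_jU_j$, where
$$C=\sum_{i<d}V_i,\qquad U_j=\sum_{i\le d}V_i+\sum_{i\le j-2}V_i. \tag{9}$$
These $d+1$ vectors span the cylinder at time $n$, and we call them its vertices. One step replaces $(U_1,\dots,U_d)$ by $(U_2,\dots,U_d,C+U_1)$. It replaces $C$ by $U_1$ if the digit is $1$, and keeps $C$ otherwise.

So the vertices at time $n$ can be written as $C_n,W_{n-d+1},\dots,W_n$, where
$$W_n=W_{n-d}+C_{n-1},\qquad C_n=\begin{cases}W_{n-d}&\text{if }\epsilon_n=1,\\C_{n-1}&\text{if }\epsilon_n=0.\end{cases} \tag{10}$$

For a vertex $U$ put $z(U)=(U\cdot p)/(U\cdot q)$. Let $\Delta_n>0$ be the diameter of the set of these values at time $n$.

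Given $\mathcal F_n$, the numbers $c\,(C\cdot q)$ and $g_j\,(U_j\cdot q)$ are independent standard exponential variables. This has two consequences.

First, with $\rho_n=q_d^{(n)}/\sum_{i<d}q_i^{(n)}$,
$$\mathbb P(\epsilon_{n+1}=1\mid\mathcal F_n)=\frac{C\cdot q}{(C+U_1)\cdot q}=\frac1{2+\rho_n}. \tag{11}$$

Second, $\xi$ is an average of the values $z(U)$, with weights uniformly distributed on a $d$-simplex. Join a level set of this affine function to two vertices where it is extremal, and compare the volume of the two pyramids with that of the simplex. This shows that
$$\text{given }\mathcal F_n,\text{ the density of }\xi\text{ is at most }d/\Delta_n. \tag{12}$$

### 6.2. The digits are nearly fair

The two branches send $q$ to
$$(q_1,\dots,q_{d-1},\,q_0+q_d,\,q_0)\qquad\text{and}\qquad(q_1,\dots,q_{d-1},\,q_0,\,q_0+q_d).$$
Their images partition the positive orthant, so the measure (3) is invariant. Its $x$-marginal has density proportional to $1/(x_1\cdots x_d)$. Integrating out $x_1,\dots,x_{d-1}$ shows that $a=x_d$ has density proportional to
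$$a^{-1}\big(-\log\max(a,1-a)\big)^{d-1},\qquad0<a<1 .$$
In particular the measure is finite. On $(0,\frac12)$ this density is $a^{d-2}$ times an increasing function. Hence $\mathbb P(a\le t)\le(2t)^{d-1}$ for $t\le\frac12$.

Use the stationary model, scaled so that $\|q\|_1=1$. Choose $p$ so that initially $z(C)=1$ and all $z(U_j)=0$. Then $\Delta_0=1$ and $e^{(0)}$ is bounded. There are only two one-step matrices, so (2) applies. By bounded convergence we also have $\frac1n\mathbb E\log\|q^{(n)}\|_1\to\lambda_1$.

Given $x$, the ray of $q$ is distributed as that of $(\zeta_i/x_i)_{0\le i\le d}$, where $x_0=1$ and the $\zeta_i$ are independent standard exponentials. Since all $x_i\le1$, for $\theta>0$ we get
$$\mathbb P(\rho_n>\theta)\le\mathbb E(1+\theta a)^{-d}\le\int_0^{1/2}\frac{(d-1)2^{d-1}t^{d-2}}{(1+\theta t)^d}\,dt=\Big(1+\frac\theta2\Big)^{-(d-1)}. \tag{13}$$
It follows that $\mathbb E\rho_n^2\le8/((d-2)(d-3))$.

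A Bernoulli$(t)$ variable has entropy at least $\log2-(1-2t)^2$. By (11),
$$h:=H(\epsilon_{n+1}\mid\mathcal F_n)\ge\log2-\frac2{(d-2)(d-3)}. \tag{14}$$

Let $\Pi_n$ be the product of $U\cdot q$ over all vertices $U$ at time $n$. By (10) and (11), the conditional probability, given $q$, of the observed first $n$ digits is $\Pi_0/\Pi_n$. By (9), $\Pi_n\le(2\|q^{(n)}\|_1)^{d+1}$ and $\Pi_0\ge1/(1+\rho_0)$. Hence
$$nh=\mathbb E\log(\Pi_n/\Pi_0)\le(d+1)n\lambda_1+o(n).$$
For $d\ge400$, this and (14) give
$$d\lambda_1\ge0.69. \tag{15}$$

### 6.3. Two almost independent vertices

Put $\ell=\lfloor d/2\rfloor$, $K=\lfloor d/12\rfloor$ and $N=Kd$. Both $W_N$ and $W_{N-\ell}$ are vertices at time $N$. Let $Z_1=z(W_N)$ and $Z_2=z(W_{N-\ell})$.

**Lemma 5.** $I(Z_1;Z_2\mid\mathcal F_0)\le\frac12$.

*Proof.* By (10), if $\epsilon_m=1$ and $n>m$, then $W_{m+1},\dots,W_n$ are determined by $\epsilon_m,\dots,\epsilon_{n-1}$ and $W_{m-d},\dots,W_{n-d}$. We use this to trace $W_N$ back to time $0$.

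Put $j_0=0$. For $0\le k<K$, let $j_{k+1}$ be the least $j$ with $j_k<j<\ell$ and $\epsilon_{N-kd-j}=1$. Say that the search *succeeds* if $j_1,\dots,j_K$ all exist. The search reads only digits with indices in
$$\mathcal S=\{N-kd-j:\ 0\le k<K,\ 0<j<\ell\}.$$

Suppose it succeeds. Then the block $(W_{N-kd-j})_{0\le j\le j_k}$ is determined by the block for $k+1$ and the digits indexed by $\mathcal S$. The block for $k=K$ consists of initial vertices. So on success, $Z_1$ is determined by $\mathcal F_0$ and $\epsilon_{\mathcal S}$.

The same search, with all indices lowered by $\ell$, applies to $Z_2$. It reads only digits indexed by $\mathcal S-\ell$, which is contained in $\mathcal S^c=\{1,\dots,N\}\setminus\mathcal S$.

We next bound the probability of failure. By (13), all of $\rho_0,\dots,\rho_{N-1}$ are at most $1$ except with probability at most $N(2/3)^{d-1}$. Generate the digits according to (11) from independent uniform variables. Outside this exceptional event, the digits then dominate a sequence of independent Bernoulli$(1/3)$ variables.

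Changing zeros to ones cannot spoil success. For the independent sequence, the search reads one new digit for each $j=1,2,\dots,\ell-1$ and stops when it has found $K$ ones. So it fails with probability $\mathbb P(\mathrm{Bin}(\ell-1,\frac13)\le K-1)$. Since $(\ell-1)/3-(K-1)\ge d/12$, Hoeffding's inequality bounds this by $e^{-d/36}$. Each of our two searches therefore fails with probability at most
$$\delta=N(2/3)^{d-1}+e^{-d/36}.$$

Given $\mathcal F_0$, each $Z_i$ takes at most $2^N$ values, and success is determined by the digits read. Thus $H(Z_1\mid\epsilon_{\mathcal S},\mathcal F_0)$ and $H(Z_2\mid\epsilon_{\mathcal S^c},\mathcal F_0)$ are each at most $\delta N\log2$. Moreover $I(\epsilon_{\mathcal S};\epsilon_{\mathcal S^c}\mid\mathcal F_0)\le N\log2-Nh$. Using (14), $N\le d^2/12$ and $d\ge400$, we conclude that
$$I(Z_1;Z_2\mid\mathcal F_0)\le\frac{2N}{(d-2)(d-3)}+2\delta N\log2<0.17+0.28.\qquad\square$$

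**Proof of part 3.** By (12), we may apply Lemma 4 conditionally on $\mathcal F_0$, with $\sigma=\Delta_0/d$ and $\Delta=\Delta_N$. Together with Lemma 5, this gives
$$\mathbb E\log(\Delta_0/\Delta_N)\le\log d+13 .$$
This argument does not use the particular choice of $p$. By stationarity it applies to every block of $N$ steps, conditionally on the past of that block. Hence
$$\mathbb E\log\Delta_{mN}\ge-m(\log d+13)\qquad(m\ge1).$$

On the other hand, (9) shows that every vertex $U$ at time $n$ satisfies
$$|z(U)-\xi|\le\frac{2\|e^{(n)}\|_1}{C_n\cdot q}=\frac{2(1+\rho_n)\|e^{(n)}\|_1}{\|q^{(n)}\|_1}.$$
By (2), $\limsup\frac1n\mathbb E\log\Delta_n\le\lambda_2-\lambda_1$. Therefore $N(\lambda_1-\lambda_2)\le\log d+13$. With (15), we obtain for $d\ge400$
$$\eta=\frac{\lambda_1-\lambda_2}{\lambda_1}\le\frac{\log d+13}{0.69\lfloor d/12\rfloor}\le\frac{18(\log d+13)}d<1 .$$
In particular $\lambda_2>0$. $\square$

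The last assertion of the Theorem follows from (1).

## 7. What remains open

Our thresholds are far above those suggested by the simulations in [5]. The Theorem leaves finitely many dimensions undecided for each algorithm. In particular, it does not identify the first dimension in which strong convergence fails.

Arnoux and Labbé [3] introduced the Reverse algorithm, whose higher-dimensional versions are proposed in [11] as candidates for strong convergence in every dimension. Our results do not address that question.
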